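\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\ur}{\emptyset}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CL}{Cl}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Norm}{N}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\title{Class numbers in towers of bounded root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Infinite families of number fields with bounded root discriminant are usually built from fields with large $p$-class groups. We prove that for every prime $p$ there is such a family in which no class number is divisible by $p$; for instance, infinitely many number fields have odd class number and root discriminant less than $92.4$. More generally, for every finite $p$-group $\Gamma$ we construct a tower of totally real fields of bounded root discriminant in which every layer has $p$-class tower group $\Gamma$.
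\end{abstract}

\section{Introduction}
Our goal in this paper is to control the $p$-part of the class group in an infinite family of number fields whose discriminants grow as slowly as possible. The root discriminant of a number field $K$ is
\[
\rd(K) = |\mathrm{disc}(K)|^{1/[K:\QQ]}.
\]
It exceeds $22.3$ once the degree is large \cite{Odlyzko}, and Golod and Shafarevich \cite{GS} showed that it can stay bounded while the degree tends to infinity. Their construction and its refinements \cite{Martinet, HM1, HMRcut} rely on class groups or ray class groups of large $p$-rank, and the known results about the resulting towers say that the $p$-class groups become large as well. Hajir and Maire \cite{HM3} construct towers in which the $p$-rank grows linearly with the degree. Answering a question from \cite{HM2}, Hajir, Maire and Ramakrishna \cite{HMRcut} prove that a maximal tame pro-$p$ extension satisfying the Golod--Shafarevich criterion always has a layer with an infinite $p$-class field tower.

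On the other side, it is not known whether infinitely many number fields have class number one, but for a single prime $p$ there are many infinite families with class number prime to $p$. Some have fixed degree \cite{Hartung, HSV}, and so their root discriminants tend to infinity. In the cyclotomic $\ZZ_p$-extension of $\QQ$ \cite{Iwasawa}, the root discriminant has the order of magnitude of the degree. One can even prescribe the $p$-class group \cite{Yahagi} or, by a theorem of Ozaki \cite{Ozaki}, any finite $p$-group as the Galois group of the $p$-class field tower. Ozaki's theorem has been refined in several directions \cite{HMRozaki, MS, Kim}. In particular, \cite{HMRozaki} gives infinitely many fields for each group, with bounds for the degree and for the number of ramified primes. None of these constructions gives an infinite family of bounded root discriminant.

It is therefore natural to ask whether the two properties are compatible: \textit{given $p$, are there infinitely many number fields of bounded root discriminant whose class numbers are prime to $p$?} To our knowledge this has been open for every $p$. We answer the question affirmatively, and we prove the corresponding strengthening of Ozaki's theorem.

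We need some notation. The prime $p$ is fixed throughout, and $h(K)$ is the class number of $K$. The word ``unramified'' always refers to the infinite places too. We call a prime ideal $\qq$ \textit{tame} if $\Norm\qq\equiv 1\bmod p$. For a finite set $S$ of tame primes of $K$, let $K_S$ be the maximal pro-$p$ extension of $K$ unramified outside $S$, and put $G_S(K) = \Gal(K_S/K)$. We keep the letter $S$ for the set of primes above $S$ in an extension of $K$. Thus $G_\ur(K)$ is the \textit{$p$-class tower group} of $K$. Its abelianization is the $p$-class group, and it is trivial exactly when $p\nmid h(K)$. For a pro-$p$ group $\Pi$ we write
\[
d(\Pi) = \dim_{\FF_p} H^1(\Pi, \FF_p)\quad\text{and}\quad r(\Pi) = \dim_{\FF_p} H^2(\Pi, \FF_p).
\]
Finally, by a \textit{$p$-tower} we mean an infinite sequence of number fields $K_0\subset K_1\subset\cdots$ in which each $K_{n+1}/K_n$ is cyclic of degree $p$. We do not require $K_n/K_0$ to be normal.

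\begin{theorem}\label{thm1}
For every prime $p$ there is a $p$-tower $\QQ = F_0\subset F_1\subset\cdots$ of totally real fields such that $\rd(F_n)$ is bounded and $p\nmid h(F_n)$ for all $n$. Moreover, for every $n\geq 0$ there is a number field of degree $5\cdot 2^n$ with odd class number and root discriminant less than $92.4$.
\end{theorem}

The proof is short, and it finds these fields inside the classical towers. It shows, for example, that the $2$-class field tower of a quadratic field is infinite if and only if it contains infinitely many fields of odd class number. Our main result replaces the trivial group by an arbitrary finite $p$-group.

\begin{theorem}\label{thm2}
Let $\Gamma$ be a finite $p$-group. There is a $p$-tower $K_0\subset K_1\subset\cdots$ of totally real fields such that $\rd(K_n)$ is bounded and
\[
G_\ur(K_n)\cong\Gamma\quad\text{for all }n\geq 0.
\]
In particular, every finite abelian $p$-group is the $p$-class group of infinitely many number fields of bounded root discriminant.
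\end{theorem}

The bound depends on $\Gamma$, and we obtain no information about the prime-to-$p$ part of the class number. We deduce Theorem~\ref{thm2} from the following version of Ozaki's theorem for an infinite group.

\begin{theorem}\label{thm3}
There is a set $S$ of five tame primes of $\QQ$ such that $G_S(\QQ)$ is infinite and the following holds. For every finite $p$-group $\Gamma$ there is a totally real number field $K$, linearly disjoint from $\QQ_S$, such that
\[
G_S(K)\cong G_S(\QQ)\times\Gamma\quad\text{and}\quad G_\ur(KF)\cong G_\ur(F)\times\Gamma
\]
for every number field $F\subset\QQ_S$. Moreover, $\Gamma$ is a direct factor of an infinite $p$-class tower group.
\end{theorem}

The plan of the proof of Theorem~\ref{thm3} is that of Ozaki \cite{Ozaki}, as streamlined in \cite{HMRozaki}. One first gains units by base changes that preserve the Galois group. One then solves central embedding problems and absorbs their ramification by further base changes. Those papers work with the Galois module structure of the units of the top field, which must therefore be a number field. Proposition~\ref{prop:main} below uses only the base field, and this is what allows the group to be infinite.

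\section{\texorpdfstring{Layers with class number prime to $p$}{Layers with class number prime to p}}\label{section:layers}
We will use repeatedly that
\begin{equation}\label{eq:closed}
E_\ur\subset K_S\quad\text{for every number field }E\text{ with }K\subset E\subset K_S.
\end{equation}
Indeed, $E_\ur K_S$ and its conjugates over $K$ are Galois pro-$p$ extensions of $K_S$. Their compositum is therefore a Galois pro-$p$ extension of $K$, and it is unramified outside $S$.

\subsection{\texorpdfstring{The group $G_S(\QQ)$}{The group GS(Q)}}\label{section:S}
Fix a set $S = \{q_1, \ldots, q_5\}$ of five prime numbers satisfying
\begin{equation}\label{eq:S}
\begin{cases}
q_i\equiv 1\bmod p\ \text{ and }\ q_i\equiv 5\bmod 8 & \text{if }p\text{ is odd},\\
q_i\equiv 1\bmod 4\ \text{ and }\ q_i\equiv 2\bmod 9 & \text{if }p = 2,
\end{cases}
\end{equation}
and put $G = G_S(\QQ)$. The second congruence in each line is needed only in Section~\ref{section:construction}.

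For each $i$, the subfield of degree $p$ of $\QQ(\zeta_{q_i})$ is totally real and ramified only at $q_i$. Since $G^{\mathrm{ab}}$ is generated by five cyclic inertia groups, we have $d(G) = 5$. For a non-empty set $S$ of tame primes of a field $K$ with signature $(r_1, r_2)$, Shafarevich's bound \cite[Chapter 11]{Koch} reads
\[
r(G_S(K))\leq d(G_S(K))+r_1+r_2-1.
\]
Hence
\begin{equation}\label{eq:dr}
d(G) = 5\quad\text{and}\quad r(G)\leq 5.
\end{equation}
A non-trivial finite $p$-group satisfies the Golod--Shafarevich inequality $r>d^2/4$ \cite[Chapter 7]{Koch}, so $G$ is infinite.

If $K$ is any number field and $E\subset K_S$ is finite over $K$, then $E/K$ is tamely ramified and its different divides $q_1\cdots q_5\OO_E$. Therefore
\begin{equation}\label{eq:rd}
\rd(E)\leq q_1\cdots q_5\rd(K).
\end{equation}

\subsection{Choosing the next layer}
If $p\nmid h(E)$, then a tamely ramified cyclic extension of $E$ of degree $p$ has class number prime to $p$ exactly when no other cyclic extension of degree $p$ is unramified outside the same set of primes. This is classical genus theory \cite{Chevalley}; see also \cite[Section 2.2]{HMRozaki}, whose argument we adapt below. The criterion is usually applied by introducing a new ramified prime. Our observation is that, inside an infinite extension, it can be met at every stage without new primes by making the ramification minimal.

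\begin{lemma}\label{lemma:step}
Let $E$ be a number field with $p\nmid h(E)$, and let $E_1/E$ be cyclic of degree $p$. Then $(E_1)_\ur$ contains a cyclic extension $E'/E$ of degree $p$ with $p\nmid h(E')$.
\end{lemma}

\begin{proof}
Let $M$ be the largest elementary abelian $p$-extension of $E$ that contains $E_1$ and is unramified over $E_1$. It lies in the Hilbert class field of $E_1$, so $A = \Gal(M/E)$ is a finite-dimensional $\FF_p$-vector space. Every inertia group in $A$ injects into $\Gal(E_1/E)$ and thus has order $1$ or $p$. These groups generate $A$, because $p\nmid h(E)$. Hence $A$ has a basis $a_1, \ldots, a_s$ in which each $a_i$ generates an inertia group. Let $E'$ be the fixed field of $\langle a_2, \ldots, a_s\rangle$. Then $E'/E$ is cyclic of degree $p$, and $\Gal(M/E')$ is generated by inertia groups of $M/E'$.

Suppose that $p\mid h(E')$. The $p$-group $\Gal(E'/E)$ fixes a non-zero element of $\Hom(\CL(E'), \FF_p)$, so there is an unramified cyclic extension $N/E'$ of degree $p$ that is normal over $E$. The group $\Gal(N/E)$ has order $p^2$, so it is abelian. It is generated by its inertia groups, and these have order at most $p$, so it is elementary abelian.

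Now $NE_1/E'E_1$ is unramified, and so is $E'E_1/E_1$ because $E'E_1\subset M$. The maximality of $M$ gives $N\subset M$. But $M/E'$ has no non-trivial unramified subextension, and we have a contradiction.
\end{proof}

\begin{prop}\label{prop:chain}
Let $k$ be a number field with $p\nmid h(k)$. Let $\Omega/k$ be an infinite Galois pro-$p$ extension such that $E_\ur\subset\Omega$ for every finite subextension $E/k$. Then $\Omega$ contains a $p$-tower $k = k_0\subset k_1\subset\cdots$ with $p\nmid h(k_n)$ for all $n$.
\end{prop}

\begin{proof}
Suppose that $k_n$ has been found. As $\Gal(\Omega/k_n)$ is a non-trivial pro-$p$ group, $\Omega$ contains a cyclic extension $E_1/k_n$ of degree $p$. Lemma~\ref{lemma:step} gives $k_{n+1}\subset (E_1)_\ur\subset\Omega$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}\label{section:proof1}
By \eqref{eq:closed}, Proposition~\ref{prop:chain} applies to $k = \QQ$ and the totally real field $\Omega = \QQ_S$. We obtain a $p$-tower
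\begin{equation}\label{eq:Fn}
\QQ = F_0\subset F_1\subset\cdots\subset\QQ_S\quad\text{with}\quad p\nmid h(F_n),
\end{equation}
and $\rd(F_n)\leq q_1\cdots q_5$ by \eqref{eq:rd}.

The proposition also applies to $\Omega = L_\ur$ whenever $p\nmid h(k)$ and $L/k$ is a finite Galois $p$-extension with an infinite $p$-class field tower. Indeed, for a finite subextension $E/k$ of $\Omega/k$ we have $E_\ur\subset (EL)_\ur\subset L_\ur$. In this case $\rd(k_n)\leq\rd(k_nL) = \rd(L)$. Take $p = 2$, the quintic field $k = \QQ(\cos(2\pi/11))$, which has class number one, and
\[
L = k(\sqrt{2}, \sqrt{-23}),\qquad \rd(L) = 11^{4/5}\cdot 2^{3/2}\cdot 23^{1/2}<92.4.
\]
Martinet \cite{Martinet} proved that $L$ has an infinite $2$-class field tower. This gives the second assertion. \qed

\section{\texorpdfstring{Central extensions of $G_{S, T}(K)$}{Central extensions of GST(K)}}
In this section $K$ is any number field, $\GG_K$ is its absolute Galois group, and $S$ and $T$ are any two disjoint finite sets of tame primes of $K$. All homomorphisms are continuous. For each place $v$ we fix a decomposition group $D_v\subset\GG_K$, with inertia group $I_v$; for infinite $v$ we set $I_v = D_v$.

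Call a homomorphism $\psi$ from $\GG_K$ to a pro-$p$ group \textit{$(S, T)$-admissible} if
\begin{itemize}
\item $\psi(I_v) = 1$ for all $v\notin S\cup T$; and
\item the procyclic group $\psi(I_\qq)$ has order at most $p$ for all $\qq\in T$.
\end{itemize}
Let $G_{S, T}(K)$ be the largest $(S, T)$-admissible quotient of $\GG_K$, so that $G_{S, \ur}(K) = G_S(K)$. We will show how to replace $G_{S, T}(K)$ by a prescribed central extension by enlarging $T$.

\subsection{The governing field}
The two lemmas of this subsection are a form of the theorem of Gras and Munnier \cite{GM}. Let $U_v$ be the group of units of $K_v$, with $U_v = K_v^\times$ for infinite $v$. By local class field theory,
\[
X_v := \Hom(U_v, \FF_p) = \Hom(D_v, \FF_p)/\Hom(D_v/I_v, \FF_p).
\]
This space has dimension one when $v$ is tame. For a character $\chi:\GG_K\to\FF_p$, let $\ram_v(\chi)$ be the class of $\chi|_{D_v}$ in $X_v$. Put
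\[
V = \{a\in K^\times:\ a\in U_vK_v^{\times p}\text{ for all }v\}/K^{\times p}\quad\text{and}\quad W = \Hom(V, \FF_p).
\]
The group $V$ is an extension of $\CL(K)[p]$ by $\OO_K^\times/\OO_K^{\times p}$. The natural maps $V\to U_v/U_v^p$ define
\[
\rho:\ \bigoplus_v X_v\to W,\qquad \rho((x_v)_v)(a) = \sum_v x_v(a).
\]
For a finite set $\Sigma$ of tame primes, let $W_\Sigma = W/\rho(\bigoplus_{v\in\Sigma}X_v)$. By Dirichlet's unit theorem,
\begin{equation}\label{eq:dimW}
\dim W_\Sigma\geq [K:\QQ]-1-|\Sigma|\quad\text{if }K\text{ is totally real}.
\end{equation}

\begin{lemma}\label{lemma:cft}
Let $x = (x_v)_v\in\bigoplus_v X_v$. There is a character $\chi:\GG_K\to\FF_p$ with $\ram_v(\chi) = x_v$ for all $v$ if and only if $\rho(x) = 0$.
\end{lemma}

\begin{proof}
Let $J$ be the id\`ele group of $K$. If an element of $\prod_v U_v$ equals $aj^p$ with $a\in K^\times$ and $j\in J$, then $a$ defines a class in $V$. Hence the sequence of compact groups of exponent $p$
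\[
V\longrightarrow\prod_v U_v/U_v^p\longrightarrow J/K^\times J^p
\]
is exact. Now take duals and apply global class field theory.
\end{proof}

\begin{lemma}\label{lemma:cheb}
Let $M/K$ be an elementary abelian extension of degree $p^d$, and let $g\in\Gal(M/K)$. There is an affine subspace $W(g)\subset W$ of codimension at most $d$ with the following property. For each $w\in W(g)$ there are infinitely many tame primes $\qq$ whose Frobenius in $M/K$ is $g$ and for which $w = \rho(x)$ for some non-zero $x\in X_\qq$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity, $K' = K(\zeta)$, and $N = K'(\sqrt[p]{V})$. Since $[K':K]$ is prime to $p$, we have $\Gal(MK'/K') = \Gal(M/K)$. For the same reason, Kummer theory identifies $\Gal(N/K')$ with $W$, where $w$ sends $\sqrt[p]{a}$ to $\zeta^{w(a)}\sqrt[p]{a}$. Let $W(g)$ consist of the restrictions to $N$ of those elements of $\Gal(MN/K')$ that induce $g$ on $M$. This is a coset of $\Gal(N/N\cap MK')$, a subgroup of index at most $p^d$.

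Let $w\in W(g)$. By the Chebotarev Density Theorem, infinitely many primes $\mathfrak{Q}$ of $K'$ of absolute degree one have Frobenius $(g, w)$ in $MN/K'$. Discard those that divide $p$ or occur in a fixed set of representatives of $V$. The prime $\qq$ of $K$ below $\mathfrak{Q}$ is then tame. The congruence $u^{(\Norm\qq-1)/p}\equiv\zeta^{x(u)}\bmod\mathfrak{Q}$ defines a non-zero $x\in X_\qq$ with $\rho(x) = w$.
\end{proof}

When $M = K$, Lemma~\ref{lemma:cheb} applies to every $w\in W$. So the condition in Lemma~\ref{lemma:cft} can always be met by adding one auxiliary prime, and we obtain the following.

\begin{lemma}\label{lemma:prescribe}
There is a character $\chi:\GG_K\to\FF_p$ for which $\ram_v(\chi)$ takes arbitrarily prescribed values at finitely many places $v$.
\end{lemma}

\subsection{Ramification of lifts}\label{section:lifts}
Let $\pi:\GG_K\to\Pi$ be a homomorphism to a pro-$p$ group, let $\widetilde{\Pi}$ be a central extension of $\Pi$ by $\FF_p$, and let $\varphi:\GG_K\to\widetilde{\Pi}$ be a lift of $\pi$. Suppose that $\pi$ is unramified at $v$. Since $D_v/I_v$ is $\widehat{\ZZ}$ or trivial, $\pi|_{D_v}$ has an unramified lift. It differs from $\varphi|_{D_v}$ by a character of $D_v$, whose class in $X_v$ we denote by $\ram_v(\varphi)$. This class is independent of the unramified lift, and it vanishes exactly when $\varphi$ is unramified at $v$. The lifts of $\pi$ are the twists $\varphi\chi$ by characters $\chi:\GG_K\to\FF_p$, and
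\[
\ram_v(\varphi\chi) = \ram_v(\varphi)+\ram_v(\chi).
\]

Now let $\pi$ be the projection onto $\Pi = G_{S, T}(K)$, and put $\Sigma = S\cup T$. The subgroup $\FF_p$ injects into some finite quotient of $\widetilde{\Pi}$, so $\ram_v(\varphi) = 0$ for all but finitely many $v\notin\Sigma$. We may therefore define
\begin{equation}\label{eq:defw}
w(\varphi) = \rho\big((\ram_v(\varphi))_{v\notin\Sigma}\big)\in W.
\end{equation}
By Lemma~\ref{lemma:cft}, twisting $\varphi$ does not change the image of $w(\varphi)$ in $W_\Sigma$. This image thus depends only on the class of $\widetilde{\Pi}$ in $H^2(\Pi, \FF_p)$. Lifts to two extensions induce a lift to their Baer sum, and the classes $\ram_v$ add. We get a linear map from a subspace of $H^2(\Pi, \FF_p)$ to $W_\Sigma$; it is the map that underlies Shafarevich's bound \cite[Chapter 11]{Koch}. Writing $B$ for its image, we have shown the following.

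\begin{lemma}\label{lemma:B}
There is a subspace $B\subset W_\Sigma$ with $\dim B\leq r(\Pi)$ that contains the image of $w(\varphi)$ for every lift $\varphi$ of $\pi$ to every central extension of $\Pi$ by $\FF_p$.
\end{lemma}

\subsection{Adding ramified primes}

\begin{prop}\label{prop:main}
Let $\Pi = G_{S, T}(K)$, $\Sigma = S\cup T$, and $d = d(\Pi)$. Suppose that
\begin{equation}\label{eq:room}
\dim W_\Sigma\geq r(\Pi)+2d.
\end{equation}
Let $\Pi'$ be a central extension of $\Pi$ by $Z = \FF_p$. Let $\psi_0:\GG_K\to\Pi'$ be a lift of the projection $\pi:\GG_K\to\Pi$ such that $\psi_0(I_\qq)$ has order at most $p$ for all $\qq\in T$. Then there are a set $R$ of $d+1$ tame primes outside $\Sigma$ and a character $\chi:\GG_K\to Z$ such that
\begin{itemize}
\item $\chi$ is unramified at every prime of $\Sigma$;
\item $\psi = \psi_0\chi$ is ramified at every prime of $R$; and
\item $\psi$ induces an isomorphism $G_{S, T\cup R}(K)\cong\Pi'$.
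\end{itemize}
\end{prop}

\begin{proof}
{\bfseries Choosing the primes.}
Let $M/K$ correspond to the Frattini quotient of $\Pi$, and let $g_1, \ldots, g_d$ be a basis of $\Gal(M/K)$. By \eqref{eq:room} and Lemmas~\ref{lemma:cheb} and~\ref{lemma:B}, the image of each $W(g_i)$ in $W_\Sigma/B$ is an affine subspace of dimension at least $d$. It is therefore not contained in the span of $i-1$ vectors. So we can choose $w_i\in W(g_i)$ one after another in such a way that
\begin{equation}\label{eq:indep}
w_1, \ldots, w_d\text{ have linearly independent images in }W_\Sigma/B.
\end{equation}
Put $w_{d+1} = w(\psi_0)-w_1-\cdots-w_d\in W$. Apply Lemma~\ref{lemma:cheb} to $M/K$ for $i\leq d$, and to the trivial extension for $i = d+1$. We obtain distinct tame primes $\qq_1, \ldots, \qq_{d+1}$ outside $\Sigma$, at which $\psi_0$ is unramified, and non-zero $x_i\in X_{\qq_i}$ with $\rho(x_i) = w_i$. For $i\leq d$, the Frobenius of $\qq_i$ in $M/K$ is $g_i$. Let $R = \{\qq_1, \ldots, \qq_{d+1}\}$.

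{\bfseries Twisting the lift.}
Since $w_1+\cdots+w_{d+1} = w(\psi_0)$, Lemma~\ref{lemma:cft} provides a character $\chi$ with
\[
\ram_v(\chi) =
\begin{cases}
0 & \text{if }v\in\Sigma,\\
x_i & \text{if }v = \qq_i,\\
-\ram_v(\psi_0) & \text{otherwise}.
\end{cases}
\]
Then $\psi = \psi_0\chi$ is unramified outside $\Sigma\cup R$, it agrees with $\psi_0$ on $I_v$ for $v\in\Sigma$, and $\psi(I_{\qq_i}) = Z$ for all $i$. Hence $\psi$ is $(S, T\cup R)$-admissible and surjective.

Suppose that the induced map $G_{S, T\cup R}(K)\to\Pi'$ is not injective. Its kernel then has an open subgroup of index $p$ that is normal in the pro-$p$ group $G_{S, T\cup R}(K)$. So $\psi$ lifts to an $(S, T\cup R)$-admissible surjection $\varphi:\GG_K\to P$, where $P$ is a central extension of $\Pi'$ by a group $Y$ of order $p$. Let $A$ be the kernel of $P\to\Pi$; it has order $p^2$. Let $\tau_i$ generate $\varphi(I_{\qq_i})$. It has order $p$ and maps to a generator of $Z$, so
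\[
A = Y\times\langle\tau_i\rangle\quad\text{for }1\leq i\leq d+1.
\]

{\bfseries Showing that $A$ is central.}
Fix $a\in A\setminus Y$. Since $Y$ is central in $P$ and $Z$ is central in $\Pi'$, the commutator map $g\mapsto [g, a]$ is a homomorphism $P\to Y$. It is trivial on $A$, so it factors through $\Pi$ and hence through $\Gal(M/K)$.

Let $\sigma_i\in\varphi(D_{\qq_i})$ be the image of a Frobenius element. The tame relation gives
\[
\sigma_i\tau_i\sigma_i^{-1} = \tau_i^{\Norm\qq_i} = \tau_i,
\]
so $\sigma_i$ centralizes $A$. Thus the commutator map vanishes on $g_1, \ldots, g_d$, and $A$ is central in $P$.

{\bfseries Removing the last prime.}
It follows that $\overline{P} = P/\langle\tau_{d+1}\rangle$ is a central extension of $\Pi$ by a group of order $p$, which we identify with $\FF_p$. The induced surjection $\overline{\varphi}:\GG_K\to\overline{P}$ is a lift of $\pi$ that is unramified outside $\Sigma\cup\{\qq_1, \ldots, \qq_d\}$. Write $\ram_{\qq_i}(\overline{\varphi}) = c_ix_i$ with $c_i\in\FF_p$. Then
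\[
w(\overline{\varphi}) = c_1w_1+\cdots+c_dw_d.
\]
By Lemma~\ref{lemma:B} and \eqref{eq:indep}, all the $c_i$ vanish. So $\overline{\varphi}$ is $(S, T)$-admissible, and $\overline{\varphi} = s\circ\pi$ for a section $s$ of $\overline{P}\to\Pi$. Such a section is not surjective, whereas $\overline{\varphi}$ is. This contradiction completes the proof.
\end{proof}

The auxiliary ramification will be removed by the usual device of Abhyankar.

\begin{lemma}\label{lemma:absorb}
Suppose that $(\psi, \chi):\GG_K\to P\times\FF_p$ induces an isomorphism $G_{S, T}(K)\cong P\times\FF_p$, and that $\chi$ is ramified at every prime of $T$. Let $K'$ be the fixed field of $\ker\chi$. Then $\psi$ induces an isomorphism $G_S(K')\cong P$.
\end{lemma}

\begin{proof}
Let $\Omega/K$ be the extension with group $G_{S, T}(K)$, so that $\psi$ identifies $\Gal(\Omega/K')$ with $P$. The inertia groups of $\Omega/K$ above $T$ have order $p$ and inject into $\Gal(K'/K)$. Hence $\Omega/K'$ is unramified outside $S$, and $\Omega\subset K'_S$. Conversely, $K'_S/K$ is a Galois pro-$p$ extension unramified outside $S\cup T$, with ramification index $p$ above $T$. So $K'_S\subset\Omega$.
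\end{proof}

\section{\texorpdfstring{Construction of $K$}{Construction of K}}\label{section:construction}
We return to the set $S$ in \eqref{eq:S} and the group $G = G_S(\QQ)$. For a number field $K$, let $\res:\GG_K\to G$ be restriction to $\QQ_S$. We say that $K$ \textit{realizes} the finite $p$-group $\Gamma$ if
\begin{itemize}
\item $K$ is totally real and the primes of $S$ are unramified in $K/\QQ$; and
\item there is an everywhere unramified homomorphism $\gamma:\GG_K\to\Gamma$ such that $(\res, \gamma)$ induces an isomorphism $G_S(K)\cong G\times\Gamma$.
\end{itemize}
To keep track of condition \eqref{eq:room}, define
\[
e(K) = [K:\QQ]-\#\{\text{primes of }K\text{ above }S\}.
\]
If $K$ is totally real and $T$ is a finite set of tame primes not above $S$, then \eqref{eq:dimW} gives
\begin{equation}\label{eq:e}
\dim W_{S\cup T}\geq e(K)-1-|T|.
\end{equation}
Note also that $e(K')\geq p\cdot e(K)$ whenever $[K':K] = p$.

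\subsection{\texorpdfstring{The case $\Gamma = 1$}{The case of the trivial group}}
Over $\QQ$, condition \eqref{eq:room} fails. We obtain the first supply of units from an extension of degree prime to $p$.

\begin{lemma}\label{lemma:base}
There is a number field $k$ that realizes the trivial group and has $e(k)\geq 22$.
\end{lemma}

\begin{proof}
Let $k$ be the maximal real subfield of $\QQ(\zeta_{128})$ if $p$ is odd, and of $\QQ(\zeta_{81})$ if $p = 2$. Its degree is $32$ or $27$, respectively, and so is prime to $p$. By \cite{vdL}, the maximal real subfield of $\QQ(\zeta_m)$ has class number one for every prime power $m$ with $\phi(m)\leq 66$. Hence $h(k) = 1$. By \eqref{eq:S}, every $q_i$ is inert in $k$, so $e(k)\geq 22$. It remains to prove that $k_S = k\QQ_S$.

Let $\Pi = G_S(k)$. As $h(k) = 1$, the Frattini quotient of $\Pi$ is generated by five cyclic inertia groups. The corresponding extension of $k$ must then be the compositum of $k$ with the five cyclic fields of degree $p$ from Section~\ref{section:S}. In particular, it is abelian over $\QQ$.

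By the Schur--Zassenhaus theorem, $\Gal(k_S/\QQ) = \Pi\rtimes\Delta$ with $\Delta\cong\Gal(k/\QQ)$. We have just seen that $\Delta$ acts trivially on the Frattini quotient of $\Pi$. Since $|\Delta|$ is prime to $p$, Burnside's theorem shows that $\Delta$ acts trivially on $\Pi$. So the fixed field of $\Delta$ is a Galois extension of $\QQ$ with group $\Pi$.

The inertia groups of $k_S/\QQ$ outside $S$ inject into $\Gal(k/\QQ)$, so they have order prime to $p$. The fixed field of $\Delta$ is therefore unramified outside $S$ and lies in $\QQ_S$. Hence $k_S = k\QQ_S$.
\end{proof}

\begin{lemma}\label{lemma:large}
There are number fields $K$ that realize the trivial group and have $e(K)$ arbitrarily large.
\end{lemma}

\begin{proof}
Suppose that $K$ realizes the trivial group and that $e(K)\geq 22$. By \eqref{eq:dr} and \eqref{eq:e},
\[
\dim W_S\geq 21\geq r(G)+2d(G).
\]
Apply Proposition~\ref{prop:main} with $T = \ur$, $\Pi' = G\times\FF_p$, and $\psi_0 = (\res, 0)$. We obtain a set $R$ and a character $\chi$, ramified exactly at $R$, such that $(\res, \chi)$ induces an isomorphism $G_{S, R}(K)\cong G\times\FF_p$.

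The fixed field $K'$ of $\ker\chi$ is totally real and unramified above $S$. By Lemma~\ref{lemma:absorb} it realizes the trivial group, and $e(K')\geq p\cdot e(K)$. We start from Lemma~\ref{lemma:base} and iterate.
\end{proof}

\subsection{\texorpdfstring{Enlarging $\Gamma$}{Enlarging the group}}

\begin{lemma}\label{lemma:grow}
Let $\Gamma'$ be a central extension of a finite $p$-group $\Gamma$ by $\FF_p$. Put $P = G\times\Gamma$ and $P' = G\times\Gamma'$. Suppose that $K$ realizes $\Gamma$ and that
\begin{equation}\label{eq:grow}
e(K)\geq r(P)+r(P')+2d(P)+2d(P')+2.
\end{equation}
Then some cyclic extension $K'/K$ of degree $p$ realizes $\Gamma'$.
\end{lemma}

The right-hand side of \eqref{eq:grow} is finite by \eqref{eq:dr} and the K\"unneth formula.

\begin{proof}
Let $\gamma:\GG_K\to\Gamma$ be as in the definition. It is unramified, so its restriction to each $D_v$ lifts to $\Gamma'$. The map
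\[
H^2(\GG_K, \FF_p)\to\prod_v H^2(D_v, \FF_p)
\]
is injective, as one sees by restricting to $K(\zeta_p)$ and using the Hasse principle for the Brauer group. Hence $\gamma$ lifts to some $\gamma_0:\GG_K\to\Gamma'$. After twisting by a character from Lemma~\ref{lemma:prescribe}, we may assume that $\gamma_0$ is unramified above $S$.

We apply Proposition~\ref{prop:main} twice. First take $T = \ur$, $\Pi' = P'$, and $\psi_0 = (\res, \gamma_0)$; condition \eqref{eq:room} holds by \eqref{eq:e} and \eqref{eq:grow}. We obtain a set $R_1$ of $d(P)+1$ primes and a twist $\gamma'$ of $\gamma_0$, still unramified above $S$, such that $(\res, \gamma')$ induces an isomorphism
\[
G_{S, R_1}(K)\cong P'.
\]

Next, Lemma~\ref{lemma:prescribe} gives a character $\chi_0$ that is unramified above $S$ and ramified at every prime of $R_1$. Take $T = R_1$, $\Pi' = P'\times\FF_p$, and $\psi_0 = (\res, \gamma', \chi_0)$. For $\qq\in R_1$, the group $\psi_0(I_\qq)$ is cyclic and killed by $p$. Moreover,
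\[
\dim W_{S\cup R_1}\geq e(K)-d(P)-2\geq r(P')+2d(P').
\]
So we obtain a set $R_2$ and a character $\chi'$, ramified exactly at $R_1\cup R_2$, such that $(\res, \gamma', \chi')$ induces an isomorphism
\[
G_{S, R_1\cup R_2}(K)\cong P'\times\FF_p.
\]

Let $K'$ be the fixed field of $\ker\chi'$. It is totally real and unramified above $S$. By Lemma~\ref{lemma:absorb}, $(\res, \gamma')$ induces an isomorphism $G_S(K')\cong G\times\Gamma'$. In particular, the restriction of $\gamma'$ to $\GG_{K'}$ is unramified outside $S$. It is unramified above $S$ by construction, so $K'$ realizes $\Gamma'$.
\end{proof}

\begin{prop}\label{prop:realize}
Every finite $p$-group $\Gamma$ is realized by some number field.
\end{prop}

\begin{proof}
Choose quotients $1 = \Gamma_0, \Gamma_1, \ldots, \Gamma_m = \Gamma$ such that each $\Gamma_{i+1}$ is a central extension of $\Gamma_i$ by $\FF_p$. By Lemma~\ref{lemma:large}, some field realizing $\Gamma_0$ satisfies \eqref{eq:grow} for all $m$ of these extensions at once. Since $e$ does not decrease when the field is extended, we may apply Lemma~\ref{lemma:grow} $m$ times.
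\end{proof}

\section{Proofs of Theorems~\ref{thm2} and~\ref{thm3}}
\subsection{Proof of Theorem~\ref{thm3}}
Let $K$ realize $\Gamma$, and identify $G_S(K)$ with $G\times\Gamma$ by means of $(\res, \gamma)$. Since $\res$ is surjective, $K$ is linearly disjoint from $\QQ_S$.

Consider a prime of $K_S$ above $S$. Its inertia group in $G_S(K)$ has trivial image in $\Gamma$, because $\gamma$ is unramified. Its image in $G$ is the full inertia group of the prime of $\QQ_S$ below it, because $K/\QQ$ is unramified at $S$. Hence the non-trivial inertia groups of $K_S/K$ are exactly the groups $I\times 1$, where $I$ runs over the non-trivial inertia groups of $\QQ_S/\QQ$.

Let $F\subset\QQ_S$ be a number field, and put $H = \Gal(\QQ_S/F)$. Let $N$ be the closed normal subgroup of $H$ generated by all the groups $I\cap H$. By \eqref{eq:closed}, $G_\ur(F) = H/N$. On the other hand, $\Gal(K_S/KF) = H\times\Gamma$, and the inertia groups $(I\cap H)\times 1$ of $K_S/KF$ generate $N\times 1$. Using \eqref{eq:closed} again, we conclude that
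\begin{equation}\label{eq:product}
G_\ur(KF) = (H\times\Gamma)/(N\times 1)\cong G_\ur(F)\times\Gamma.
\end{equation}

For the last assertion we use the following result from \cite[Section 3.1]{HMRcut}. If $S$ is a non-empty finite set of tame primes of a field $k$ with signature $(r_1, r_2)$, and $d(G_S(k))>2+2\sqrt{r_1+r_2}$, then some finite subextension of $k_S/k$ has an infinite $p$-class field tower. As $d(G) = 5>4$, we can choose $F$ in \eqref{eq:product} so that $G_\ur(F)$ is infinite. \qed

\subsection{Proof of Theorem~\ref{thm2}}
Let $K$ be the field in Theorem~\ref{thm3}, let $F_n$ be the fields in \eqref{eq:Fn}, and put $K_n = KF_n$. These fields are totally real. They form a $p$-tower because $K$ and $\QQ_S$ are linearly disjoint. Since $K_n\subset K_S$, inequality \eqref{eq:rd} gives
\[
\rd(K_n)\leq q_1\cdots q_5\rd(K)\quad\text{for all }n.
\]
Finally, $G_\ur(F_n)$ is trivial because $p\nmid h(F_n)$. So \eqref{eq:product} gives $G_\ur(K_n)\cong\Gamma$. \qed

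\end{document}
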